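\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fQ}{\mathfrak Q}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ork}{ork}
\DeclareMathOperator{\core}{core}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
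\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Finite Images of Cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Finite morphism, klt singularity, quotient singularity, vector field}

\begin{abstract}
A normal germ that is finitely covered by a smooth one is a quotient
singularity. We solve the corresponding problem for covers that are smooth
only in some directions. If a cylinder $B\times\A^k$ over a germ of klt type
maps finitely onto a normal germ $Y$, then a quasi-\'etale cover of $Y$ is
again a cylinder $V\times\A^k$. This reduces the classification of the finite
images of $B\times\A^k$ to the case $k=0$. As consequences, the preimage of
the non-quotient locus under a finite morphism from a klt variety is invariant
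under all vector fields, and Lazarsfeld's theorem on the images of projective
space extends to klt cones.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Let $f:X\to Y$ be a finite surjective morphism between germs of normal complex
varieties. Gurjar \cite{Gurjar} and Koll\'ar \cite[2.24]{Kollar} predicted
that $Y$ is a quotient singularity whenever $X$ is smooth. For surfaces this
is due to Brieskorn \cite{Brieskorn}. The general case has just been proved,
independently, by Liu \cite{Liu} and Xu \cite{Xu}, both building on a special
case in \cite{OpenAI}. Their theorem can be put as follows: if $X$ is the germ
of $\A^n$, then so is a quasi-\'etale cover of $Y$, that is, a finite cover
that is \'etale in codimension one.

A singular germ may still be smooth in some directions. It is a
\emph{cylinder} $X=B\times\A^k$ exactly if it carries $k$ vector fields that
are independent at the base point. The theorem of Liu and Xu leaves open
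whether these directions pass to $Y$. There is no evident way to transport
them: $f$ need not respect the product structure, and the trace of a
non-vanishing vector field usually vanishes at a point of ramification.
The question is already open in its first case, where $k=1$ and the
singularity of $Y$ is isolated. There it asks whether a single non-vanishing
vector field on $X$ forces $Y$ to be a quotient singularity.

We answer the question affirmatively for all $X$ of klt type, in every
dimension and without any assumption on $Y$. Our main result,
Theorem~\ref{th-main}, provides a factorization
$$
B\times\A^k\;\longrightarrow\;V\times\A^k\;\longrightarrow\;Y
$$
whose second arrow is quasi-\'etale. In Theorem~\ref{th-class} we show that
the smooth factor can, moreover, be cancelled. If $B$ has no quasi-\'etale
covers, then the normal finite images of $B\times\A^k$ are precisely the finite
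quotients of the germs $V\times\A^k$, where $V$ is a normal finite image of
$B$. When $B$ is a point, this is the conjecture of Gurjar and Koll\'ar. We do
not know whether the klt assumption on $X$ can be removed.

Both \cite{Liu} and \cite{Xu} show that $X$ is flat over a quasi-\'etale cover
of $Y$, and then regularity descends. For singular $X$ this flatness is false,
see (\ref{exNode}). What survives is an inclusion of ideals that holds only
along the axis $\{0\}\times\A^k$ of the cylinder,
Proposition~\ref{prop-key}. We apply it to the largest proper ideal on the
target that is preserved by all derivations. To prove the inclusion, we use
Xu's method of building a linear form on an endomorphism ring out of Frobenius
powers. His construction needs the Frobenius morphism of $X$ to be flat. We
use its flatness only on the axis, and control the transversal direction by
the splitting ideals of $B$.

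Section~\ref{lang} sets up the language of smooth factors. In
Section~\ref{oper} we attach two ideals to a finite extension, and in
Section~\ref{charp} we relate them in positive characteristic. The main results
are contained in Section~\ref{main}. Finally, Section~\ref{global} treats
global consequences. The preimage of the non-quotient locus of $Y$, and of each
of its natural strata, cannot be moved by a connected group acting on $X$, nor
by deforming $f$. Moreover, normal images of klt cones are cones up to a
quasi-\'etale cover. This extends the description of the images of $\PP^n$ by
Lazarsfeld \cite{Lazarsfeld} and Liu \cite[Theorem 1.7]{Liu}. For isolated
singularities, the main result takes the following form.

\medskip
\noindent{\bf Corollary~\ref{cor-isolated}.}
{\em Let $Y$ be a normal isolated singularity. If $Y$ is finitely covered by a
germ of klt type that carries a non-vanishing vector field, then $Y$ is a
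quotient singularity.}

\section{The language of smooth factors}\label{lang}

\subsection{Germs}\label{germs}
A \emph{germ} is the spectrum of the henselian local ring of a normal complex
variety at a closed point. This point is always denoted by $0$. We write
$\A^k$ also for the germ of affine space, and products are understood as germs
of products. By \cite[Corollary 2.6]{Artin}, germs with isomorphic completions
are isomorphic.

A \emph{cover} is a finite surjective morphism of germs. It is
\emph{quasi-\'etale} if it is \'etale in codimension one. The quasi-\'etale
covers of $Y$ correspond to the subgroups of finite index in the fundamental
group of the smooth locus of a small analytic representative. In particular,
those of $Y\times\A^k$ are of the form $Y'\times\A^k$. The germ $Y$ is a
quotient singularity if and only if it has a smooth quasi-\'etale cover.

A germ is of \emph{klt type} if some representative $X$ carries an effective
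$\Q$-divisor $\Delta$ such that $(X,\Delta)$ is klt. A variety is of klt type
if all its germs are. This property passes to quasi-\'etale covers. By
\cite{Braun}, the above fundamental group of a germ of klt type is finite.
Thus such a germ has a maximal quasi-\'etale cover.

\subsection{Rank and core}\label{rankCore}
Let $Y=\Spec R$ be a germ with maximal ideal $\fm$. All derivations are
$\C$-linear, and we have $\Der(\widehat R)=\Der(R)\otimes_R\widehat R$. An
ideal is called \emph{differential} if every derivation preserves it.

\begin{definition}\label{def-rank}
The \emph{rank} $\rk Y$ is the rank of the pairing
$\Der(R)\times\fm/\fm^2\to\C$, $(\xi,a)\mapsto\xi(a)(0)$.
\end{definition}

The following lemma is classical.

\begin{lemma}\label{lem-core}
A germ $Y$ of rank $m$ is isomorphic to $W\times\A^m$ with $\rk W=0$. The ideal
$\fc$ of $\{0\}\times\A^m$ is the largest proper differential ideal of $R$.
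\end{lemma}

\begin{proof}
If $\xi(y)$ is a unit for some $y\in\fm$, then
$\widehat R\cong(\widehat R/y)[[y]]$ by Zariski's lemma
\cite[Lemma 4]{Zariski}. Hence $Y$ splits off a factor $\A^1$.

Now let $A$ be the completed local ring of a germ $W$. Every derivation of $A$
extends to $A[[y_1,\ldots,y_l]]$. Conversely, if we restrict a derivation of
$A[[y]]$ to $A$ and expand it in powers of $y$, then the coefficients are
derivations of $A$. This shows that $\rk(W\times\A^l)=\rk W+l$, and the first
claim follows by induction. If $\rk W=0$, then all these coefficients preserve
the maximal ideal of $A$, so $\fc$ is differential. Finally, a proper
differential ideal generates a proper ideal of $\widehat{R/\fc}=\C[[y]]$ that
is stable under all $\partial/\partial y_i$. Such an ideal is zero.
\end{proof}

We call $\core(Y):=V(\fc)$ the \emph{core} of $Y$. It is smooth of dimension
$\rk Y$, and all vector fields are tangent to it. In a suitable representative,
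the germs at the points of the core are all isomorphic to $Y$, and their cores
are the germs of $\core(Y)$. If $Y=B\times\A^k$ is any decomposition, then
$\core(Y)=\core(B)\times\A^k$ contains the axis $\{0\}\times\A^k$.

\subsection{The orbifold rank}\label{orbRank}
Derivations lift to quasi-\'etale covers, so the rank cannot drop when we pass
to such a cover.

\begin{definition}\label{def-ork}
The \emph{orbifold rank} $\ork Y$ is the maximum of $\rk Y'$ over all
quasi-\'etale covers $Y'\to Y$.
\end{definition}

Any two quasi-\'etale covers are dominated by a third. Hence the orbifold rank
does not change under quasi-\'etale covers. We have
$\ork(Y\times\A^k)=\ork Y+k$, and $\ork Y=\dim Y$ holds exactly for quotient
singularities.

For a normal variety $Y$ of dimension $n$ we put
$$
Y_j:=\{y\in Y\mid \ork(Y,y)\leq j\}.
$$
These sets are closed. Indeed, if $\ork(Y,y)\geq k$, then an \'etale
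neighborhood of $y$ has a finite quasi-\'etale cover that is \'etale over some
$W\times\A^k$. The set $Y_{n-1}$ is the non-quotient locus of $Y$.

\section{Linear operators of a finite extension}\label{oper}

\subsection{Two ideals}\label{twoIdeals}
Let $R\subseteq S$ be a finite extension of noetherian rings, together with an
$R$-linear retraction $r:S\to R$. For normal domains over $\C$ we always take
the normalized trace $r=\frac1d\Tr$, where $d$ is the degree. We regard
$$
\Lambda:=\End_R(S)
$$
as a finite $S$-module via $(su)(t)=s\cdot u(t)$. It contains $\id$ and $r$.

\begin{definition}\label{def-ideals}
For an ideal $I\subseteq R$ we set
$$
\begin{array}{rcl}
J(I)&:=&\{s\in S\mid \varphi(s)\in I\mbox{ for all }\varphi\in\Hom_R(S,R)\},
\\[0.7ex]
\fd&:=&\{\Phi(\id-r)\mid \Phi\in\Hom_S(\Lambda,S)\}.
\end{array}
$$
\end{definition}

Both are ideals of $S$, and both commute with flat base change on $R$. Directly
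from the definition we obtain
$$
IS\subseteq J(I),\qquad r(J(I))\subseteq I,\qquad
u(J(I))\subseteq J(I)\ \mbox{ for all }u\in\Lambda.
$$
If $S$ is free over $R$, then $J(I)=IS$. The link to vector fields is the
following observation.

\begin{lemma}\label{lem-der}
If $I\subseteq R$ is a differential ideal and $\partial$ is a derivation of
$S$, then $\partial(I)\subseteq J(I)$.
\end{lemma}

\begin{proof}
For each $\varphi\in\Hom_R(S,R)$, the restriction of $\varphi\circ\partial$ to
$R$ is a derivation of $R$. So it maps $I$ into $I$.
\end{proof}

\subsection{Primitive covers}\label{primitive}
We call a cover $X\to Y$ \emph{primitive} if it does not factor through a
quasi-\'etale cover of $Y$ of degree greater than one. Every cover is a
primitive one followed by a quasi-\'etale one: it suffices to choose an
intermediate quasi-\'etale cover of maximal degree.

Let $R\subseteq S$ be the rings of a cover, with fraction fields
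$K\subseteq L$. Let $E/K$ be a finite Galois extension containing $L$, with
group $G$, and let $H\subseteq G$ be the subgroup fixing $L$. The integral
closure $T$ of $R$ in $E$ is local because $R$ is henselian. Denote by
$N\subseteq G$ the normal subgroup generated by the inertia groups of the
primes of height one in $T$. An intermediate ring $T^{G'}$ is quasi-\'etale
over $R$ if and only if $N\subseteq G'$. Thus the cover is primitive if and
only if $G=NH$.

The next lemma is Step 2 in the proof of \cite[Proposition 3.1]{Xu}. We repeat
the argument to show that it does not use the regularity of $S$.

\begin{lemma}\label{lem-primitive}
For a primitive cover, the ideal $\fd\subseteq S$ is proper.
\end{lemma}

\begin{proof}
Let $\Phi\in\Hom_S(\Lambda,S)$. It extends to an $E$-linear form on
$E\otimes_S\Lambda=\Hom_K(L,E)$. For $\gamma\in G$ put
$b_\gamma:=\Phi(\gamma|_L)\in E$.

Let $\fQ\subseteq T$ be a prime of height one and $\fq:=\fQ\cap R$. Then
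$S_\fq$ is free over the discrete valuation ring $R_\fq$. Choose a basis
$a_1,\ldots,a_d\in S$, and view the dual basis $v_1,\ldots,v_d$ inside
$\Lambda_\fq$. Since $\gamma|_L=\sum_i\gamma(a_i)v_i$, we get
$$
b_\gamma=\sum_i\gamma(a_i)\,\Phi(v_i)
\quad\mbox{with}\quad \Phi(v_i)\in S_\fq\subseteq T_\fQ.
$$
Hence $b_\gamma\in T_\fQ$, and $b_{\tau\gamma}-b_\gamma\in\fQ T_\fQ$ whenever
$\tau$ lies in the inertia group of $\fQ$. As $T$ is normal, it follows that
$b_\gamma\in T$, and that all $b_\gamma$ with $\gamma\in N$ are congruent
modulo the maximal ideal of $T$. Because $G=NH$, every embedding of $L$ into
$E$ over $K$ is the restriction of an element of $N$. Since $r$ is the average
of these embeddings, $\Phi(r)$ is congruent to $b_1=\Phi(\id)$.
\end{proof}

\section{The situation in positive characteristic}\label{charp}

\subsection{Splitting ideals}\label{splitting}
In this section $\F$ is a finite field of characteristic $p$, and $q=p^e$. Let
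$(A,\fn_A)$ be a complete noetherian local $\F$-domain with residue field
$\F$. An additive map $\psi:A\to A$ is \emph{$q^{-1}$-linear} if
$\psi(a^qc)=a\psi(c)$ for all $a,c\in A$. We assume that $A$ is \emph{strongly
$F$-regular} \cite{HH}. This means that for every $c\neq0$ there are an
$e\geq 1$ and a $q^{-1}$-linear $\psi$ with $\psi(c)=1$.

The splitting ideals of $A$, cf.\ \cite{AE}, are
$$
\fb_e:=\{c\in A\mid \psi(c)\in\fn_A\mbox{ for all $q^{-1}$-linear }\psi\}.
$$
The ideal $\fb_e$ contains the Frobenius power $\fn_A^{[q]}$, so
$A_e:=A/\fb_e$ is finite-dimensional over $\F$. Each $q^{-1}$-linear $\psi$
gives an $\F$-linear form
$$
\ell_\psi:A_e\to\F,\qquad c\mapsto(\psi(c)\bmod\fn_A)^q.
$$
These forms have no common kernel, so they span the dual space of $A_e$.

Composing with a Frobenius splitting shows that $\fb_{e+1}\subseteq\fb_e$, and
strong $F$-regularity says that $\bigcap_e\fb_e=0$. Since $A$ is complete,
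Chevalley's lemma implies that each power of $\fn_A$ contains $\fb_e$ for
$e\gg0$.

\subsection{Frobenius powers along the axis}\label{axis}
We now put
$$
S:=A[[x_1,\ldots,x_k]],\qquad \fp:=\fn_AS,\qquad P:=S/\fp=\F[[x]].
$$
Images in $P$ are denoted by a bar. Let $R\subseteq S$ be a noetherian subring
over which $S$ is finite, and let $r:S\to R$ be an $R$-linear retraction that
satisfies $r(s^p)=r(s)^p$ for all $s$. We fix an ideal $I\subseteq R$ and write
$J:=J(I)$.

If $S$ is regular, then $J^{[q]}$ is stable under $\Lambda$, as in the proof of
\cite[Lemma 2.1]{Xu}. The following lemma is our substitute for this fact. It
refers to the ring $S/\fb_eS=A_e\otimes_\F P$.

\begin{lemma}\label{lem-axis}
For $b\in J$ and $u\in\Lambda$, the image of $u(b^q)$ in $A_e\otimes_\F P$ lies
in $A_e\otimes_\F\bar J^{[q]}$.
\end{lemma}

\begin{proof}
Let $\psi:A\to A$ be $q^{-1}$-linear. For $\alpha\in\{0,\ldots,q-1\}^k$ define
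$$
\Psi_\alpha:S\to S,\qquad
\sum_\nu c_\nu x^\nu\;\longmapsto\;\sum_\beta\psi(c_{\alpha+q\beta})\,x^\beta .
$$
This is a $q^{-1}$-linear map of $S$, and for all $s\in S$ we have
\begin{equation}\label{eq-expand}
(\ell_\psi\otimes1)(s)=\sum_\alpha x^\alpha\,\overline{\Psi_\alpha(s)}^{\,q}.
\end{equation}
The map $t\mapsto\Psi_\alpha(u(t^q))$ is additive. For $a\in R$ we have
$$
\Psi_\alpha\big(u((at)^q)\big)=\Psi_\alpha\big(a^qu(t^q)\big)
=a\,\Psi_\alpha\big(u(t^q)\big).
$$
So this map belongs to $\Lambda$, and therefore it preserves $J$. In
particular, $\Psi_\alpha(u(b^q))\in J$ for all $\alpha$. By \eqref{eq-expand}
we obtain $(\ell_\psi\otimes1)(u(b^q))\in\bar J^{[q]}$. Since the $\ell_\psi$
span the dual of $A_e$, the claim follows.
\end{proof}

\subsection{Comparing the two ideals}\label{compare}
For $A=\F$, the following argument reduces to the one in \cite[\S2]{Xu}.

\begin{proposition}\label{prop-charp}
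In the situation of {\rm(\ref{axis})}, if $\fd\neq S$, then
$J\subseteq IS+\fp$.
\end{proposition}

\begin{proof}
Suppose that the inclusion fails, that is, $\bar J\neq IP$. By Nakayama's lemma
there is a nonzero $P$-linear map $\lambda:\bar J\to P/(x)=\F$ that vanishes on
$IP$. Choose $b\in J$ with $\lambda(\bar b)=1$. Since $r(b)\in I$, we may
replace $b$ by $b-r(b)$ and assume that $r(b)=0$. Then $r(b^q)=0$ for all $q$.

The Frobenius morphism of $P$ is flat. Hence the Frobenius pull back of
$\lambda$ is a $P$-linear map
$$
\lambda_q:\bar J^{[q]}\to P/(x_1^q,\ldots,x_k^q)
\quad\mbox{with}\quad \lambda_q(\bar b^{\,q})=1.
$$
Put $\fa_e:=\fb_eS+(x_1^q,\ldots,x_k^q)$. By Lemma~\ref{lem-axis} we can define
$$
\Phi_e:\Lambda\to A_e\otimes_\F P/(x_1^q,\ldots,x_k^q)=S/\fa_e,\qquad
u\mapsto(1\otimes\lambda_q)\big(u(b^q)\big).
$$
This map is $S$-linear because $1\otimes\lambda_q$ is linear over
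$A_e\otimes_\F P$. Since $\fn_A^{[q]}\subseteq\fb_e$, the image of $b^q$ in
$A_e\otimes_\F P$ is $1\otimes\bar b^{\,q}$. Thus $\Phi_e(\id)=1$, while
$\Phi_e(r)=0$.

Fix a finite presentation of the $S$-module $\Lambda$. An $S$-linear map
$\Phi:\Lambda\to S$ with $\Phi(\id-r)=1$ is then the same as a solution of a
finite system of linear equations $M\xi=\eta$ over $S$. The map $\Phi_e$ solves
this system modulo $\fa_e$. By (\ref{splitting}), each power of the maximal
ideal of $S$ contains some $\fa_e$. Krull's intersection theorem, applied to
the cokernel of $M$, shows that the system has a solution in $S$. Hence
$1\in\fd$, a contradiction.
\end{proof}

\section{Cylinders and their images}\label{main}

\subsection{Return to characteristic zero}\label{return}
We use Takagi's theorem \cite[Corollary 3.4]{Takagi} in the following form. If
a complex affine variety $X$ carries a klt boundary, then, for a model of $X$
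over a suitable finitely generated $\Z$-subalgebra of $\C$, all closed fibers
are strongly $F$-regular. We also use that strong $F$-regularity passes to
localizations, to completions and to direct summands, cf.\ \cite[\S3]{HH}.

\begin{proposition}\label{prop-key}
Let $X=B\times\A^k$ be a germ of klt type, and let $X\to Y$ be a primitive
cover with rings $R\subseteq S$. Denote by $\fp\subseteq S$ the ideal of
$\{0\}\times\A^k$. Then every ideal $I\subseteq R$ satisfies
$$
J(I)\subseteq IS+\fp.
$$
\end{proposition}

\begin{proof}
By passing to a sufficiently small \'etale neighborhood, we represent the cover
by a finite surjection $X\to Y$ of normal affine varieties with the following
properties. The base point $x\in X$ is the only point over the base point
$y\in Y$. The variety $X$ carries a klt boundary, the ideal $I$ is defined on
$Y$, and the product structure is given by an \'etale morphism
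$X\to B\times\A^k$.

The ideals $J(I)$ and $\fd$ of this representative induce those of the germ.
By Lemma~\ref{lem-primitive}, the ideal $\fd$ vanishes at $x$. Suppose that the
proposition fails. Then the module
$$
Q:=(J(I)+\fp)/(IS+\fp)
$$
has a nonzero fiber at $x$.

We spread out all these data, and the map $r$, over a finitely generated
$\Z$-subalgebra $D\subseteq\C$ in which the degree $d$ is invertible. The points
$x$ and $y$ become sections over $D$. The objects $J(I)$, $\fd$ and $Q$ arise
from finitely many finite modules by forming $\Hom$, kernels, images and
cokernels. By generic freeness we may localize $D$ so that these constructions
commute with the passage to closed fibers. We may also assume the following for
each closed fiber:
\begin{itemize}
\item[(i)] $X\to Y$ is a generically \'etale finite surjection of varieties of
degree $d$, the point $x$ is the only one over $y$, and $r$ is the normalized
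trace;
\item[(ii)] $X$ is strongly $F$-regular, and $X\to B\times\A^k$ is \'etale;
\item[(iii)] $\fd$ vanishes at $x$, and $Q$ has a nonzero fiber at $x$.
\end{itemize}
Fix a closed fiber, defined over a finite field $\F$. The trace of a separable
field extension commutes with $p$-th powers, and $d^p=d$ in $\F$. Hence
$r(s^p)=r(s)^p$.

Now complete at $x$ and $y$. By (i) this is a flat base change on $Y$, so (iii)
remains true. The identity for $r$ persists by continuity. By (ii), the
completed local ring of $X$ is $A[[x_1,\ldots,x_k]]$, where $A$ is the
completed local ring of $B$, and $\fp$ becomes the ideal generated by $\fn_A$.
The ring $A$ is strongly $F$-regular, being a direct summand of $A[[x]]$. We
are thus in the situation of (\ref{axis}), and (iii) contradicts
Proposition~\ref{prop-charp}.
\end{proof}

\subsection{Smooth factors descend}\label{descend}
We can now prove the main result.

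\begin{theorem}\label{th-main}
Let $X$ be a germ of klt type.
\begin{itemize}
\item[(i)] A primitive cover $X\to Y$ maps $\core(X)$ into $\core(Y)$. In
particular, $\rk Y\geq\rk X$.
\item[(ii)] If $X=B\times\A^k$, then every cover $X\to Y$ factors as
$X\to V\times\A^k\to Y$, where the second map is a quasi-\'etale cover.
\item[(iii)] Every cover $X\to Y$ satisfies $\ork Y\geq\ork X$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Write $X=B\times\A^k$ with $k=\rk X$, so that the ideal $\fp$ of the axis
is the ideal of the core. Let $\partial_1,\ldots,\partial_k$ be the coordinate
vector fields of $\A^k$, and let $\fc\subseteq R$ be the ideal of $\core(Y)$.
It is differential by Lemma~\ref{lem-core}. Thus Lemma~\ref{lem-der} and
Proposition~\ref{prop-key} give
$$
\partial_i(\fc)\;\subseteq\;J(\fc)\;\subseteq\;\fc S+\fp
\qquad\mbox{for }i=1,\ldots,k.
$$
Consequently, $\fc$ generates a proper ideal of $\widehat{S/\fp}=\C[[x]]$ that
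is stable under all partial derivatives. This ideal is zero, that is,
$\fc\subseteq\fp$. So $\core(X)$ maps into $\core(Y)$. As the map is finite,
we obtain $\rk Y=\dim\core(Y)\geq k$.

(ii) Factor the cover into a primitive cover $X\to Y'$ and a quasi-\'etale
cover $Y'\to Y$. By (i) we have $\rk Y'\geq k$, and Lemma~\ref{lem-core}
applies.

(iii) Apply (ii) to a quasi-\'etale cover of $X$ of maximal rank.
\end{proof}

\begin{corollary}\label{cor-isolated}
Let $Y$ be a normal isolated singularity. If $Y$ is finitely covered by a germ
of klt type that carries a non-vanishing vector field, then $Y$ is a quotient
singularity.
\end{corollary}

\begin{proof}
By Theorem~\ref{th-main} there is a quasi-\'etale cover $V\times\A^1\to Y$. By
the purity of the branch locus, it is \'etale away from the base point. Hence
$V\times\A^1$ is smooth away from the base point, which forces $V$ to be
smooth.
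\end{proof}

\subsection{Cancelling the smooth factor}\label{cancel}
Theorem~\ref{th-main} does not yet relate $V$ to $B$. To do so, we may replace
$B$ by its maximal quasi-\'etale cover, see (\ref{germs}); every image of the
old cylinder is an image of the new one.

\begin{theorem}\label{th-class}
Let $B$ be a germ of klt type without nontrivial quasi-\'etale covers. A germ
$Y$ admits a cover $B\times\A^k\to Y$ if and only if
$$
Y\cong(V\times\A^k)/\Gamma,
$$
where $V$ admits a cover $B\to V$, and $\Gamma$ is a finite group acting freely
in codimension one.
\end{theorem}

\begin{proof}
The condition is clearly sufficient. Conversely, put $X:=B\times\A^k$, and
factor the given cover into a primitive cover $g:X\to Y'$ and a quasi-\'etale
cover $Y'\to Y$. The germ $X$ has no nontrivial quasi-\'etale covers, so $g$
factors through every quasi-\'etale cover of $Y'$. Hence $Y'$ has no nontrivial
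ones either. The Galois closure of $Y'\to Y$ is quasi-\'etale over $Y'$, and so
$Y=Y'/\Gamma$ with $\Gamma$ acting freely in codimension one.

Write $Y'=W\times\A^m$ with $\rk W=0$. By Theorem~\ref{th-main} we have
$m\geq k$. Choose representatives of $X$ and $Y'$ that are \'etale over
$B\times\A^k$ and $W\times\A^m$, such that $X$ is of klt type and $g$ is
finite. Let $C\subseteq Y'$ be the preimage of $\{0\}\times\A^m$, and put
$Z:=g^{-1}(C)$. Then $\dim Z=m$.

Let $z\in Z$ be any closed point. The germ $(Y',g(z))$ is isomorphic to $Y'$,
and its core is the germ of $C$. Since it has no nontrivial quasi-\'etale
covers, $(X,z)\to(Y',g(z))$ is primitive. By Theorem~\ref{th-main}(i), the core
of $(X,z)$ lies in $Z$. In particular, $Z$ contains the germ at $z$ of the
fiber of $X\to B$ through $z$. These fibers have dimension $k$. Therefore the
image of $Z$ in $B$ has dimension at most $m-k$, and so has
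$Z_0:=Z\cap(B\times\{0\})$.

Returning to germs, choose a linear surjection $\pi:\A^m\to\A^{m-k}$ whose
kernel meets $g(Z_0)\subseteq\{0\}\times\A^m$ only in the origin. The
composition
$$
B=B\times\{0\}\;\stackrel{g}{\longrightarrow}\;W\times\A^m
\;\stackrel{\id\times\pi}{\longrightarrow}\;W\times\A^{m-k}=:V
$$
has only the base point in its fiber over $0$. So it is a finite morphism of
germs. It is surjective because $\dim B=\dim V$. Finally,
$Y'\cong V\times\A^k$.
\end{proof}

\subsection{Example: The three-dimensional node}\label{exNode}
Let $B$ be the germ of the quadric cone $z_{00}z_{11}=z_{01}z_{10}$. It is klt
and has no nontrivial quasi-\'etale covers. Its singularity is isolated, so
$\ork B=0$. By Corollary~\ref{cor-isolated}, all vector fields on a cover of
$B$ of klt type vanish at the base point. On the other hand, the coordinate
ring $\C[a_ib_j]$ of the cone is a direct summand of the polynomial ring
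$\C[a_0,a_1,b_0,b_1]$. Thus Theorem~\ref{th-main} does not extend from finite
to split extensions.

The map $z_{ij}\mapsto z_{ij}^2$ is a primitive cover $B\to B$. Denote its
rings by $R\subseteq S$. Sorting the monomials by the parities of their
exponents in $a_0,a_1,b_0,b_1$ decomposes $S$ into $R$-modules of rank one. One
of them is minimally generated by the two elements $z_{00}z_{10}$ and
$z_{01}z_{11}$. It is not free, so no linear form maps it onto $R$. It follows
that $S$ is not flat over $R$, and that
$$
z_{00}z_{10}\in J(\fm)\setminus\fm S.
$$
The same holds after multiplying both sides by $\A^k$. So the term $\fp$ cannot
be dropped from Proposition~\ref{prop-key}.

\section{Global consequences}\label{global}

\subsection{The non-quotient strata}\label{strata}
Recall the closed subsets $Y_j$ from (\ref{orbRank}). Liu's theorem
\cite[Theorem 1.1]{Liu} says that a finite surjection $f:X\to Y$ of normal
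$n$-folds satisfies $f^{-1}(Y_{n-1})\subseteq X_{n-1}$. For $X$ of klt type we
obtain this inclusion for all strata, together with a rigidity of their
preimages.

\begin{theorem}\label{th-strata}
Let $f:X\to Y$ be a finite surjective morphism of normal complex varieties with
$X$ of klt type. Then the following holds for every $j$.
\begin{itemize}
\item[(i)] We have $f^{-1}(Y_j)\subseteq X_j$. If $X=Y$, then
$f^{-1}(X_j)=X_j$.
\item[(ii)] The set $f^{-1}(Y_j)$ is invariant under every local vector field
on $X$, and hence under every connected algebraic group acting on $X$.
\item[(iii)] Let $f$ belong to a family $(f_t)_{t\in T}$ over a smooth
connected curve such that $X\times T\to Y\times T$, $(x,t)\mapsto(f_t(x),t)$,
is finite. Then the set $f_t^{-1}(Y_j)$ does not depend on $t$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) The inclusion is Theorem~\ref{th-main}(iii). If $X=Y$, then the closed sets
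$f^{-l}(X_j)$ form a descending chain. So $f^{-l-1}(X_j)=f^{-l}(X_j)$ for some
$l$, and we apply the surjective map $f^l$.

(ii) Let $x\in f^{-1}(Y_j)$. Factor $(X,x)\to(Y,f(x))$ into a primitive cover
onto a germ $Y'$ and a quasi-\'etale cover. The orbifold rank of $Y'$ is
constant along $\core(Y')$, and it agrees with that of $Y$ at the image points.
Hence $\core(Y')$ maps into $Y_j$. By Theorem~\ref{th-main}(i), the core of
$(X,x)$ lies in $f^{-1}(Y_j)$. Since vector fields are tangent to the core, an
integral curve meets $f^{-1}(Y_j)$ in an open and closed subset of itself.

(iii) We have $(Y\times T)_{j+1}=Y_j\times T$. Apply (ii) to the morphism
$X\times T\to Y\times T$ and to the vector fields along $T$.
\end{proof}

Note that in (ii) the group is not assumed to act on $Y$. For instance, if $X$
is toric, then the preimage of the non-quotient locus of $Y$ is a union of
torus orbits.

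\subsection{Images of cones}\label{cones}
By a \emph{graded ring} we mean a normal, finitely generated domain
$A=\bigoplus_{i\geq0}A_i$ with $A_0=\C$. A \emph{cone with $k$ free variables}
is a variety $\Proj A[x_1,\ldots,x_k]$, where the $x_i$ have positive degrees.
For $A=\C$ these are the weighted projective spaces. If $A$ is the homogeneous
coordinate ring of a projectively normal variety and all $x_i$ have degree
one, we obtain the usual cone with vertex $\PP^{k-1}$. We speak of a \emph{klt
cone} if $\Spec A$ is of klt type. This holds, for example, if $A$ is the
anticanonical ring of a Fano manifold.

\begin{theorem}\label{th-cones}
Let $X$ be a klt cone with $k\geq1$ free variables, and let $f:X\to Y$ be a
surjective morphism onto a normal projective variety of positive dimension.
Then $f$ is finite and factors as $X\to Y'\to Y$, where $Y'$ is a cone with $k$
free variables and $Y'\to Y$ is finite and \'etale in codimension one.
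\end{theorem}

\begin{proof}
Write $X=\Proj S$ with $S=A[x_1,\ldots,x_k]$, and put
$U:=\Spec S\setminus\{0\}$. Note that $\dim S\geq2$. Let $\mathcal L$ be very
ample on $Y$. Its pull back to $U$ defines a class in $\Cl(S)=\Cl(A)$ that is
trivial in the local ring of a point $(0,a)\in U$ on the axis. The map from
$\Cl(A)$ to the class group of this local ring is injective. Indeed,
$\Cl(A)=\Cl(A_{A_+})$ because $A$ is graded, and the local ring is faithfully
flat over $A_{A_+}$. So the pull back of $\mathcal L$ is trivial, and its
$\C^*$-linearization is given by a character. After rescaling degrees, we
obtain an inclusion of graded rings
$$
R:=\bigoplus_{i\geq0}\Gamma(Y,\mathcal L^i)\;\subseteq\;S
$$
that induces $f$. The ideal $R_+$ has no zeros on $U$. Hence $S$ is finite over
$R$, and $f$ is finite.

Let $T$ be the integral closure of $R$ in the Galois closure of the fraction
field of $S$, and define $H,N\subseteq G$ as in (\ref{primitive}). The ring $T$
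is the normalization of a component of a tensor power of $S$ over $R$. So it is
a graded ring, and it has a single point over the vertex of $\Spec R$. The
finite group $G$ is normalized by $\C^*$, hence commutes with it. The finitely
many primes of height one with nontrivial inertia are homogeneous, so they pass
through the vertex. It follows that $R':=T^{NH}\subseteq S$ is a graded ring
that is \'etale over $R$ in codimension one. It also follows that the Galois
and inertia groups do not change when we henselize at the vertices. By
(\ref{primitive}), the germ of $\Spec S\to\Spec R'$ at the vertex is a
primitive cover.

By Theorem~\ref{th-main}, the vertex of $\Spec R'$ has rank at least $k$.
Taking homogeneous components, we find a homogeneous element $y_1\in R'_+$ and
a homogeneous derivation $\xi$ of $R'$ with $\xi(y_1)=1$. Since $\xi$ has
negative degree, it is locally nilpotent, and hence $R'=(\ker\xi)[y_1]$. The
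vertex of $\Spec(\ker\xi)$ has rank at least $k-1$. By induction,
$R'=A'[y_1,\ldots,y_k]$ for a graded ring $A'$. We put $Y':=\Proj R'$.

Finally, $\Spec R\setminus\{0\}\to Y$ is a $\C^*$-bundle. Therefore
$\Spec R'\setminus\{0\}\to Y$ is smooth over the complement of a subset of
codimension at least two. It factors through the equidimensional surjection
onto $Y'$, so $Y'\to Y$ cannot be ramified along a divisor.
\end{proof}

\begin{remark}
The Galois closure of $R'$ over $R$ is \'etale over $R'$ in codimension one.
By (\ref{orbRank}), its vertex has rank at least $k$, too. Thus, in the
situation of Theorem~\ref{th-cones}, the variety $Y$ is itself the quotient of
a cone with $k$ free variables by a finite group.
\end{remark}

\end{document}
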